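\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,fullpage}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mbh}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sff}{\mathrm{I\!I}}
\DeclareMathOperator{\ricc}{Ric}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Embeddedness and uniqueness of phase transitions]{Phase transitions with prescribed mean curvature: embeddedness, uniqueness, and Morse theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

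\begin{document}

\begin{abstract}
We classify the phase transitions with prescribed mean curvature that have bounded energy and Morse index in a generic closed manifold of dimension three to seven. For small $\eps$ they are in one-to-one, index-preserving correspondence with the embedded boundaries having that mean curvature, which may change sign. In an arbitrary metric, we show that a limit interface cannot touch itself unless it carries a Jacobi field. We also treat the volume-constrained problem, and deduce Morse inequalities for embedded hypersurfaces of prescribed mean curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a closed connected Riemannian manifold and let $h\in C^\infty(M)$. We study the equation
\begin{equation}\label{eq:pde}
\eps^2\Delta u=W'(u)+\eps h,\qquad W(u)=\tfrac14(1-u^2)^2 .
\end{equation}
Put $e_0=2\sqrt2/3$ and $c=2h/e_0$. The solutions of \eqref{eq:pde} are the critical points of
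\[
E_{\eps,h}[u]=e_0^{-1}\int_M\Big(\tfrac\eps2|\nabla u|^2+\eps^{-1}W(u)+h(u-1)\Big).
\]
As $\eps\to0$ this energy approximates $A_c[\Omega]=|\partial\Omega|-\int_\Omega c$, where $\Omega$ is the phase $\{u\approx-1\}$. The following is known about the critical points of the two functionals.
\begin{itemize}
\item Solutions of bounded energy concentrate on integral varifolds \cite{HT,RT}.
\item Suppose $h>0$, $3\le n\le 7$, and the Morse index is bounded. Bellettini--Wickramasekera \cite{BW} showed that the limit consists of a hypersurface of mean curvature $c$, which may touch itself, and possibly a minimal hypersurface of even multiplicity. Self-tangencies are likewise allowed in the min-max theory of Zhou--Zhu \cite{ZZ}.
\item For embedded limits of multiplicity one, Mantoulidis \cite{M} obtained sharp asymptotics and convergence of the spectrum.
\end{itemize}
Three questions close the paper \cite{M}. They ask, among other things, in which settings self-tangencies are absent, whether the solution near a nondegenerate hypersurface is unique, and what happens when the enclosed volume is prescribed. We address these by identifying the critical points of the two functionals with each other.

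We need some terminology. A \emph{$c$-boundary} is an open set $\Omega\subset M$ whose boundary is the image of a smooth immersion $\iota:\Sigma^{n-1}\to M$ of a closed manifold, such that:
\begin{itemize}
\item the unit normal $\nu$ pointing out of $\Omega$ satisfies $H:=\divg_\Sigma\nu=c$;
\item each point has at most two preimages, and where it has two, the sheets are tangent and do not cross;
\item the set $\cT\subset\Sigma$ where $\iota$ is not injective has measure zero.
\end{itemize}
It is \emph{embedded} if $\cT=\emptyset$. We count $\emptyset$ and $M$ as embedded $c$-boundaries of index zero. Index and Jacobi fields refer to the operator
\[
J=\Delta_\Sigma+|\sff|^2+\ricc(\nu,\nu)+\partial_\nu c
\]
on all of $\Sigma$. We call $(g,h)$ \emph{bumpy} if no $c$-boundary has a nonzero Jacobi field. We call $h$ \emph{admissible} if $0$ is a regular value of $h$ and the mean curvature of $\{h=0\}$ vanishes only on a null set. Nowhere vanishing functions are admissible. If $0$ is a regular value of $h$, then for generic $g$ the function $h$ is admissible and $(g,h)$ is bumpy \cite{Wh}.

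\begin{theo}\label{theo:main}
Suppose $3\le n\le7$. In (a) and (b), let $h$ be admissible.
\begin{enumerate}[label=(\alph*)]
\item Let $u_i$ solve \eqref{eq:pde} with $\eps_i\to0$ and with bounded energy and index. A subsequence converges with multiplicity one to a $c$-boundary. This $c$-boundary is embedded, or else it has a nonzero Jacobi field.
\item Let $(g,h)$ be bumpy, $\Lambda\in\RR$, and $p\ge0$. The set $\cC$ of embedded $c$-boundaries with $A_c\le\Lambda$ and index at most $p$ is finite. Suppose none of them has $A_c=\Lambda$. Then, for all small $\eps$, there is a bijection
\[
\cC\ni\Omega\longmapsto u^\Omega_\eps\in\{\text{solutions of \eqref{eq:pde} with }E_{\eps,h}\le\Lambda\text{ and index}\le p\}.
\]
Each $u_\eps^\Omega$ is nondegenerate, has the same index as $\Omega$, and converges to $\Omega$ with multiplicity one.
\item Let $0<\mathfrak v<|M|$. Suppose that, for every constant $c\in\RR$, each $c$-boundary of volume $\mathfrak v$ is embedded, has $c\ne0$, and is nondegenerate under volume-preserving variations. Then the conclusions of (b) hold for the critical points of perimeter at volume $\mathfrak v$ and the critical points of $E_{\eps,0}$ on $\{\int_Mu=|M|-2\mathfrak v\}$, with the constrained index on both sides.
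\end{enumerate}
\end{theo}

\begin{coro}\label{coro:morse}
Let $(g,h)$ be as in Theorem \ref{theo:main} (b), and let $N_j$ be the number of embedded $c$-boundaries of index $j$. If $N_0,\dots,N_p$ are finite, then
\[
N_p-N_{p-1}+\dots+(-1)^pN_0\ge(-1)^p .
\]
\end{coro}

Bumpiness does not forbid $c$-boundaries that touch themselves. Part (a) says that solutions of bounded index never converge to them. The reason is that two nearly touching layers must be much farther than $\eps$ apart, or else a hole opens between them. On the other hand, each layer has mean curvature $c+O(\eps)$. Only a Jacobi field can produce the necessary displacement.

The local uniqueness and index statements (Theorem \ref{theo:unique}) hold for all $n\ge2$ and all $h$. The global statements are limited to the dimensions where limit interfaces are smooth. We do not settle the harder existence and multiplicity problems that remain for $n=2$ and $n\ge8$; see Section \ref{sec:open}. Remarks \ref{rema:sheets}, \ref{rema:touch} and \ref{rema:unique} describe the earlier work on which each step draws.

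\section{Preliminaries on $A_c$ and $E_{\eps,h}$}

\subsection{Known results}

Let $\mbh(t)=\tanh(t/\sqrt2)$, so that $\int(\mbh')^2=e_0$. Consider solutions $u_i$ of \eqref{eq:pde} with $\eps_i\to0$, with $h_i\to h$ smoothly, and with bounded energy. Put $c_i=2h_i/e_0$ and $\mu_i=(\frac{\eps_i}2|\nabla u_i|^2+\eps_i^{-1}W(u_i))\,d\mu_g$. We use the following results.

\begin{enumerate}[label=(\Alph*)]
\item\label{A} (\cite{HT,RT,G}.) We have $\mu_i(B_r)\le Cr^{n-1}$. Along a subsequence, $\mu_i$ and $\eps_i|\nabla u_i|^2d\mu_g$ converge to $e_0\|V\|$ for an integral varifold $V$, and $u_i\to1-2\cdot\mathbf 1_\Omega$ in $L^1$. Moreover $|u_i|\to1$ locally uniformly off $\spt\|V\|$. These results are local. They apply to blow-ups at scales $r_i\to0$ with $\eps_i/r_i\to0$, and there $V$ is stationary in $\RR^n$. We say that $u_i$ converges to a $c$-boundary $\Omega$ \emph{with multiplicity one} if $\|V\|$ is the area measure of $\partial\Omega$.

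\item\label{B} (\cite[Theorem 1.2]{L}.) If $n\le7$, every stable solution $U:\RR^n\to(-1,1)$ of $\Delta U=W'(U)$ with energy $O(R^{n-1})$ in $B_R$ equals $\mbh(x_n)$ after a rigid motion.

\item\label{C} (\cite[Theorem 1 (b) and Section 4]{M}.) Near a point where $V$ is a smooth embedded hypersurface of multiplicity one, $\{u_i=0\}$ converges to it in $C^{2,\alpha}$, and
\[
\|H-c_i\|_{C^0}+\eps_i^\alpha[H-c_i]_\alpha=O(\eps_i).
\]
If $d_i$ is the signed distance to $\{u_i=0\}$, then in a fixed neighborhood of the point
\begin{equation}\label{eq:expansion}
u_i+\tfrac12\eps_ih_i=\mbh(d_i/\eps_i)+O\big(\eps_i\mbh'(d_i/\eps_i)+\eps_i^2\big).
\end{equation}
(For our $W$, the correction term $\mathbb I$ of \cite{M} is $-\frac12$ plus a multiple of $\mbh'$.)

\item\label{D} (\cite[Section 5]{M}.) Suppose $u_i$ converges with multiplicity one to an embedded $c$-boundary. Put $Q(f)=-\int_\Sigma fJf$ and $Q_i(w)=\int_M\eps_i|\nabla w|^2+\eps_i^{-1}W''(u_i)w^2$. There are functions $Z_i$ supported near $\Sigma$, a linear decomposition $w=w^\parallel Z_i+w^\perp$ with $w^\parallel$ a function on $\Sigma$, and $\gamma>0$, such that
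\begin{gather*}
Q_i(w)\ge\eps_i^2\big(e_0Q(w^\parallel)-o(1)\|w^\parallel\|_{H^1}^2\big)+\gamma\eps_i^{-1}\|w^\perp\|_{L^2(M)}^2,\\
Q_i(fZ_i)=\eps_i^2\big(e_0Q(f)+o(1)\|f\|_{H^1}^2\big),\qquad
\int_MfZ_i=2\eps_i\Big(\int_\Sigma f+o(1)\|f\|_{L^2}\Big).
\end{gather*}
\end{enumerate}

\subsection{A normal form}

Set $v=u+\frac12\eps h$ and $S=S(v)=(1-v^2)/\sqrt2$. Then $W'=SS'$, $S''=-\sqrt2$, and $\mbh'=S(\mbh)$. Equation \eqref{eq:pde} becomes
\begin{equation}\label{eq:v}
\eps^2\Delta v=S(S'+\eps c)+\eps^2b,\qquad b=\tfrac34h^2v-\tfrac18\eps h^3+\tfrac12\eps\Delta h,
\end{equation}
and
\begin{equation}\label{eq:W2}
W''(u)=(S')^2-\sqrt2S+\eps cS'+O(\eps^2).
\end{equation}
The maximum principle gives $|v|\le1+C\eps^2$. Where $\frac34\le|v|\le1$ we have $\eps^2\Delta(1-|v|)\ge\frac54(1-|v|)-C\eps^2$. The usual exponential barrier therefore gives
\begin{equation}\label{eq:decay}
|S|\le C\exp\big(-\eps^{-1}\dist(\cdot,\{|v|\le\tfrac34\})\big)+C\eps^2 .
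\end{equation}
Each $\eps$-ball centered on $\{|v|\le\frac34\}$ carries energy at least $C^{-1}\eps^{n-1}$. Counting such balls with \ref{A} and summing \eqref{eq:decay}, we obtain
\begin{equation}\label{eq:SL1}
\int_{B_r}|S|\le C\eps r^{n-1},\qquad \eps\le r\le1 .
\end{equation}

Write $D=\eps|\nabla v|$ and $P=S-D$. By interior estimates, $D$ is bounded. Where $D>0$, put $\nu=\nabla v/|\nabla v|$ and $H=\divg\nu$.

\begin{lemm}\label{lemm:P}
Where $D>0$,
\begin{align}
\eps D(H-c)&=\eps\partial_\nu P+(S'+\eps c)P+\eps^2b,\label{eq:H}\\
\eps^2\Delta P&=\big((S')^2+\eps cS'+\sqrt2D\big)P-\eps^2D|\nabla\nu|^2+O(\eps^2).\label{eq:P}
\end{align}
Moreover $P\ge-C\eps^2$ on $M$.
\end{lemm}

\begin{proof}
To get \eqref{eq:H}, insert $\eps^2\Delta v=\eps\partial_\nu D+\eps DH$ and $\eps\partial_\nu S=S'D$ into \eqref{eq:v}. Next, \eqref{eq:v}, \eqref{eq:W2} and the Bochner formula give
\begin{align}
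\eps^2\Delta S&=W''(u)S+\sqrt2(S^2-D^2)+O(\eps^2),\label{eq:S}\\
\eps^2\Delta D&=W''(u)D+\eps^2D|\nabla\nu|^2+O(\eps^2).\label{eq:D}
\end{align}
Their difference is \eqref{eq:P}.

Consider a negative minimum of $P$. If $D=0$ there, then $P=S\ge-C\eps^2$. Otherwise $D>\max\{S,0\}$, so the coefficient of $P$ in \eqref{eq:P} is at least $1-C\eps$. Since $\Delta P\ge0$ at the minimum, $P\ge-C\eps^2$ again.
\end{proof}

\section{Limits of bounded index}

In this section $3\le n\le7$, the solutions $u_i$ are as in Section 2.1, and $\Gamma_i=\{v_i=0\}$. We often omit the subscript $i$.

\begin{prop}\label{prop:limit}
Suppose the $u_i$ have bounded index. After passing to a subsequence, there are a finite set $\cP\subset M$ and a closed immersed hypersurface $\iota:\Sigma\to M$ with $H=c$, inducing $V$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Near each point of $M\setminus\cP$, the set $\Gamma_i$ consists of ordered graphs with alternating orientations, and these converge in $C^1$ to the sheets of $\Sigma$.
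\item For compact $K\subset M\setminus\cP$, we have $\int_{\Gamma_i\cap K}|H-c_i|\le C_K\eps_i$.
\item If $h$ is admissible, then $u_i$ converges with multiplicity one to a $c$-boundary.
\end{enumerate}
\end{prop}

\begin{rema}\label{rema:sheets}
For $h\equiv0$, sheeting theorems are due to Wang--Wei \cite{WW}, Chodosh--Mantoulidis \cite{CM}, and Liu--Luo--Wang--Wei--Wei--Wu \cite{L}. The last of these papers estimates $S-D$ by means of stability, building on Tonegawa \cite{T}, and we use the same quantity. What matters below is that the error in (b) remains $O(\eps)$ in the presence of $h$.
\end{rema}

\begin{lemm}\label{lemm:force}
Suppose $u_i$ is stable in $B_{4r_i}(x_i)$, where $r_i\le1$ and $\eps_i/r_i\to0$. Then $\Gamma_i\cap B_{3r_i}(x_i)$ is smooth for large $i$, and $\eps_i|\sff|\to0$ uniformly on it. For $x\in B_{r_i}(x_i)$ and $0<r\le r_i/2$,
\begin{equation}\label{eq:force}
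|\Gamma_i\cap B_r(x)|\le Cr^{n-1},\qquad
\int_{\Gamma_i\cap B_r(x)}\big(|\sff|^2+\eps_i^{-1}|H-c_i|\big)\le Cr^{n-3}.
\end{equation}
\end{lemm}

\begin{proof}
Fix $\beta<1$. By \ref{A} and \ref{B}, every blow-up of $v_i$ at scale $\eps_i$, about points of $B_{3r_i}(x_i)\cap\{|v_i|\le\beta\}$, is one-dimensional. Hence $P\to0$ and $\eps|\nabla\nu|\to0$ uniformly on this set. This proves the first assertion and the area bound. It also proves \eqref{eq:force} for $r\le4\eps$, so we assume $r\ge4\eps$.

Stability says that $\int\eps^2|\nabla\phi|^2+W''(u)\phi^2\ge0$. Take $\phi=S\eta$ and use \eqref{eq:S}. Then take $\phi=D\eta$ and use \eqref{eq:D}, which holds as Kato's inequality across $\{D=0\}$. We get
\begin{align}
\sqrt2\int S(S+D)P\eta^2&\le\eps^2\int S^2|\nabla\eta|^2+C\eps^2\int|S|\eta^2,\label{eq:stabS}\\
\int_{\{D>0\}} D^2|\nabla\nu|^2\eta^2&\le\int D^2|\nabla\eta|^2+C\int D\eta^2.\label{eq:stabD}
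\end{align}
By Lemma \ref{lemm:P}, $D\le S+C\eps^2$ and $S(S+D)P\ge-C\eps^2|S|$. So a standard cutoff and \eqref{eq:SL1} give
\begin{equation}\label{eq:bulk}
\int_{B_{2r}(x)\cap\{|v|\le0.95\}}\big(|P|+\eps^2|\nabla\nu|^2+\eps^2\big)\le C\eps^3r^{n-3}.
\end{equation}

Now rescale a ball $B_{2\eps}(y)$, $y\in\Gamma$, by $\eps^{-1}$. On it $|v|\le0.95$, $D$ is bounded below, and all derivatives of $v$ are bounded. The part of the gradient of \eqref{eq:v} orthogonal to $\nu$ reads
\[
\Delta\nu+2\nabla_{\nabla\log D}\,\nu+|\nabla\nu|^2\nu=O_{C^1}(\eps^2).
\]
Differentiating gives $\Delta|\nabla\nu|^2\ge-C(|\nabla\nu|^2+\eps^4)$, so $|\nabla\nu|^2$ satisfies a mean value inequality. Interior estimates for \eqref{eq:P} then bound $P$ in $C^1$ near $y$. In the original scale, \eqref{eq:H} yields
\[
\eps^2|\sff|^2(y)+\eps|H-c|(y)\le C\eps^{-n}\int_{B_{2\eps}(y)}\big(|P|+\eps^2|\nabla\nu|^2+\eps^2\big).
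\]
Integrate over $y\in\Gamma\cap B_r(x)$ and apply \eqref{eq:bulk}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Let $\theta$ be the constant of Lemma \ref{lemm:C1} in Appendix \ref{app:C1}. For $x\in\Gamma$, let $\rho(x)$ be the largest radius such that $\Gamma$ contains a graph through $x$, of slope at most $\theta$, over the disc of that radius in $T_x\Gamma$. Here we use normal coordinates and cap the radius by a small constant.

We claim that there is $a>0$ such that $\rho(x)\ge ar$ whenever $u$ is stable in $B_r(x)$, $r\le1$, and $\eps\le ar$. If not, point picking gives $x_i$ with $\rho_i=\rho(x_i)\to0$, and $R_i\to\infty$, such that on $B_{R_i\rho_i}(x_i)$ the solution is stable and $\rho\ge\rho_i/2$. Lemma \ref{lemm:force} gives $\rho_i/\eps_i\to\infty$. Rescale by $\rho_i^{-1}$.

By \eqref{eq:force} and Lemma \ref{lemm:C1}, the local sheets are bounded in number and converge in $C^1$ to minimal graphs. These graphs do not cross. By the maximum principle they form a properly embedded minimal hypersurface in $\RR^n$, with Euclidean area growth and locally constant multiplicity.

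Each level set $\{v=s\}$, $|s|<1$, converges in the same way, and $D\to S(s)$ on it. By \eqref{eq:SL1}, the part of $\eps^{-1}D^2d\mu_g$ lying in $\{|v|>\beta\}$ has local mass $O(1-\beta)+o(1)$. The coarea formula and lower semicontinuity therefore let us pass to the limit in \eqref{eq:stabD}, whose last term scales away. So the limit is stable, and it is a union of hyperplanes by Schoen--Simon \cite{SS}. The $C^1$ convergence now gives $\rho(x_i)\ge2\rho_i$, a contradiction. The claim follows.

Since the index is bounded, a subsequence is stable in a neighborhood of each point outside some finite set $\cP$. The claim and Lemmas \ref{lemm:force} and \ref{lemm:C1} give (a) and (b). The coarea argument above shows that the limit sheets induce $V$.

We next extend the sheets across $q\in\cP$. The index bound limits the number of disjoint annuli that are unstable for all large $i$. Hence there is $r_q>0$ such that every annulus compactly contained in $B_{r_q}(q)\setminus\{q\}$ is stable for infinitely many $i$. In this punctured ball the limit satisfies $|\sff|\le C/\dist(\cdot,q)$, by the claim. It also satisfies $\int|\sff|^2\eta^2\le\int|\nabla\eta|^2+C\eta^2$, by \eqref{eq:stabD}.

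So its tangent cones at $q$ are smooth and stable away from the origin, and are hyperplanes by Simons's theorem. The sheets are ordered. Thus near $q$ they form finitely many punctured discs, each with density one at $q$ and bounded mean curvature. Each disc extends smoothly across $q$ by Allard's theorem and elliptic regularity.

Finally let $h$ be admissible. A hypersurface with $H=c$ meets $\{h=0\}$ in a null set. Indeed, at a density point of the intersection the two agree to second order, so $\{h=0\}$ has zero mean curvature there.

Suppose three consecutive sheets meet at a point. The outer two have the same orientation, so they coincide nearby by the maximum principle. The middle one then coincides with them and has the opposite orientation. This forces $h=0$ on an open piece, which we have just excluded. Similarly, $h=0$ at each density point of $\cT$, so $\cT$ is null. This proves (c).
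\end{proof}

\section{Self-tangencies}

For $y\in\cT$, let $y'$ be the other point with the same image. Write $\cT=\cT_+\sqcup\cT_-$, where $y\in\cT_+$ if the thin region between the two sheets lies outside $\Omega$. Both sets are compact.

\begin{theo}\label{theo:touch}
In the setting of Proposition \ref{prop:limit} (c), suppose that $h_i=h$ for all $i$ and that $\cT\ne\emptyset$. Then there is a smooth $\xi\not\equiv0$ on $\Sigma$ with
\[
J\xi=0,\qquad \pm\big(\xi(y)+\xi(y')\big)\le0\quad\text{for }y\in\cT_\pm .
\]
\end{theo}

\begin{rema}\label{rema:touch}
Self-tangencies were previously excluded by perturbing the metric \cite{Wh}, and for the mountain pass in positive Ricci curvature \cite{BWo}. Theorem \ref{theo:touch} concerns a fixed metric and any index. Extracting a Jacobi field from the layers is an idea of \cite{CM}, and our sliding barriers are close to those of Guaraco--Marques--Neves \cite{GMN}.
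\end{rema}

Pull everything back to $\Sigma\times(-4\delta,4\delta)$ by the normal exponential map, with coordinates $(y,z)$. For a function $w$ on $\Sigma$, let $\cM(w)$ be the value of $H-c$ on its graph. Thus $\cM(0)=0$, and the linearization of $\cM$ at $0$ is $-J$.

Let $\cP'=\cT\cap\iota^{-1}(\cP)$, a finite set. By Proposition \ref{prop:limit} and \ref{C}, the sheets of $\Gamma_i$ over compact subsets of $\Sigma\setminus\cP'$ are graphs of functions $f_i\to0$. Away from $\cT$, the function $f_i$ differs by $O(\eps_i^2)$ from the one whose graph is $\{u_i=0\}$.

Since $\cT$ is null, it has a neighborhood $N_0$ of arbitrarily small measure. Fix one that contains no component of $\Sigma$ and carries a smooth $\varphi>0$ with $J\varphi\le-1$ on $\overline{N_0}$.

\begin{lemm}\label{lemm:barrier}
Let $N\Subset N_0\setminus\cT_-$ be a smooth neighborhood of $\cT_+$. There is $C_N$ with the following property. Let $w_i$ be smooth functions on a fixed neighborhood of $\overline N$, tending to $0$ in $C^2$. Suppose that $\cM(w_i)\le-C_N\eps_i$ there, and that $w_i\le f_i-2\eps_i$ on a fixed neighborhood of $\partial N$. Then:
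\begin{enumerate}[label=(\alph*)]
\item on each compact subset of $N\setminus\cP'$, we have $f_i\ge w_i-\eps_i$ for large $i$;
\item for each $y\in\cT_+$, we have $\eps_i^{-1}(w_i(y)+w_i(y'))\to-\infty$.
\end{enumerate}
The analogous statement for $\cT_-$ follows on replacing $(u,h)$ by $(-u,-h)$.
\end{lemm}

\begin{proof}
Since $\overline N$ misses $\cT_-$, we may shrink $\delta$ so that $\overline N\times[-\delta,0)$ maps into $\Omega$. Fix a small $s_0>0$. For $0\le s\le s_0$ we have $\cM(w_i-s\varphi)\le-C_N\eps$. Let $d_s$ be the signed distance to the graph of $w_i-s\varphi$, positive above it, and set
\[
B_s=\mbh(d_s/\eps)+K\eps^2 .
\]
We have $\Delta d_s-c\le-C_N\eps+C|d_s|$ and $W''(\mbh)=2-3\sqrt2\,\mbh'$. So for small $\eps$ the left side of \eqref{eq:v} minus the right side, evaluated at $B_s$, is at most
\[
\eps^2\big((3\sqrt2K-C_N)\mbh'-2K+C\big),
\]
with $C$ independent of $K$. This is negative if $K$ is large and $C_N=5K$. Hence $B_s$ cannot touch $v$ from above at an interior point of $N\times(-\delta,\delta)$.

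Recall that $v\le1+C\eps^2$ everywhere, and that $v\le-1+C\eps^2$ on compact subsets of $\Omega$ by \eqref{eq:decay}. For large $K$ it follows that $v<B_{s_0}$ on $\overline N\times[-\delta,\delta]$. It also follows that $v<B_0\le B_s$ wherever $|z|$ is bounded away from zero. Over $\partial N$ and for small $|z|$, we have $d_0\ge d_i+\eps$, with $d_i$ as in \ref{C}. Since $\mbh(t+1)\ge\mbh(t)+C^{-1}\mbh'(t)$, the expansion \eqref{eq:expansion} gives $v<B_0$ there too, if $K=K(N)$ is large. Decreasing $s$ from $s_0$ to $0$, we conclude that
\begin{equation}\label{eq:barrier}
v\le\mbh(d_0/\eps)+K\eps^2\quad\text{on }N\times(-\delta,\delta).
\end{equation}
This implies (a).

Suppose (b) fails, so that $w_i(y)+w_i(y')\ge-L\eps_i$ along a subsequence, for some $L>0$. Take normal coordinates centered at the point $x_i\in M$ corresponding to $(y,w_i(y))$, with the $x_n$-axis along $\partial_z$. Applying \eqref{eq:barrier} near both $y$ and $y'$ gives, in a fixed ball,
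\begin{equation}\label{eq:slab}
v\le\mbh\Big(\eps^{-1}\big(\min\{x_n,\,2L\eps-x_n\}+o(1)|x|+C|x|^2\big)\Big)+K\eps^2 .
\end{equation}
Let $r_i=\dist(x_i,\{v_i\ge-\frac34\})$. Then $r_i\to0$, because $\iota(y)\in\spt\|V\|$.

If $r_i/\eps_i\to\infty$, blow up at scale $r_i$. By \ref{A} we obtain a stationary integral varifold whose support meets $\partial B_1$. By \eqref{eq:slab} and \eqref{eq:decay}, its support lies in $\{x_n=0\}\setminus B_1$. This contradicts the constancy theorem.

Otherwise, blow up a subsequence at scale $\eps_i$. We obtain a solution $U\not\equiv-1$ of $\Delta U=W'(U)$ on $\RR^n$ with
\[
-1\le U\le\min\{\mbh(x_n),\mbh(2L-x_n)\}.
\]
Let $t_*<\infty$ be the largest $t$ with $U\le\mbh(x_n-t)$, and let $R$ be large. Suppose $\mbh(x_n-t_*)-U$ has a positive infimum on $\{|x_n|\le R\}$. Then the inequality persists on this slab for slightly larger $t$. It persists on $\{x_n\ge R\}$ by the second upper bound for $U$. It persists on $\{x_n\le-R\}$ by the maximum principle, since $W''>0$ on $[-1,-\frac34]$. This contradicts the choice of $t_*$, so the infimum is zero. By the strong maximum principle, a limit of horizontal translates of $U$ then equals $\mbh(x_n-t_*)$. This contradicts $U\le\mbh(2L-x_n)$.
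\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:touch}]
Fix disjoint neighborhoods $N_\pm$ of $\cT_\pm$ as in Lemma \ref{lemm:barrier}. Fix a compact set $K\subset\Sigma\setminus\cT$ whose interior contains $\Sigma\setminus(N_+\cup N_-)$, and put $m_i=\sup_K|f_i|\to0$.

For a large constant $C$, the lemma applies on $N_+$ to $w_i=-C(m_i+\eps_i)\varphi$, and its analog applies on $N_-$. Since $\cT\neq\emptyset$, part (b) gives
\begin{equation}\label{eq:m}
m_i/\eps_i\to\infty .
\end{equation}
Part (a) gives $\pm f_i\ge-Cm_i$ on compact subsets of $N_\pm\setminus\cP'$ for large $i$, with $C$ independent of the subset. So $f_i/m_i$ is bounded on at least one side near every point of $\Sigma\setminus\cP'$.

Take a small ball in $\Sigma\setminus\cP'$. If it misses $\cT$, replace $f_i$ on it by the graph function of $\{u_i=0\}$. The operator $\cM$ is a positive multiple of one in divergence form. So Proposition \ref{prop:limit} or \ref{C} gives a linear equation $\mathcal L_if_i=F_i$ in divergence form, where $\|F_i\|_{L^1}\le C\eps_i$ and the coefficients of $\mathcal L_i$ converge uniformly to those of $J$.

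Write $f_i=a_i+b_i$, where $\mathcal L_ib_i=F_i$ and $b_i$ has zero boundary values. Then $\|b_i\|_{W^{1,1}}\le C\eps_i$ by \cite{St}, and $\mathcal L_ia_i=0$. The positive or the negative part of $a_i$ is $O(m_i)$ in $L^1$. So $a_i/m_i$ is bounded on one side in the interior, and Harnack's inequality applies to it.

Each component of $\Sigma$ meets the interior of $K$, and it stays connected when $\cP'$ is removed. A chain of balls therefore shows that $f_i/m_i$ is locally bounded in $L^1$, and interior estimates bound $a_i/m_i$ in $H^1$. By \eqref{eq:m}, a subsequence of $f_i/m_i$ converges to a solution $\xi$ of $J\xi=0$ on $\Sigma\setminus\cP'$. By \ref{C} the convergence is locally uniform off $\cT$. Hence $\sup_K|\xi|=1$.

Let $\zeta_0$ be any smooth function with $\zeta_0<\xi$ on $N_+\setminus\cP'$. For a smaller neighborhood $N$ of $\cT_+$, solve $J\zeta=1$ in $N$ with $\zeta=\zeta_0$ on $\partial N$, and extend $\zeta$ smoothly. By \eqref{eq:m}, Lemma \ref{lemm:barrier} applies to $w_i=m_i\zeta$. It gives $\zeta(y)+\zeta(y')\le0$ on $\cT_+$. As $|N|\to0$ we have $\sup_N|\zeta-\zeta_0|\to0$, by the maximum principle on sets of small measure. Therefore
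\begin{equation}\label{eq:test}
\zeta_0(y)+\zeta_0(y')\le0\quad\text{for }y\in\cT_+ .
\end{equation}

Near a point of $\cP'\cap\cT_+$ the function $\xi$ is bounded below. So its isolated singularity is either removable or a pole at which $\xi\to+\infty$. A pole contradicts \eqref{eq:test}. Thus $\xi$ is smooth near $\cT_+$, and \eqref{eq:test} gives the asserted inequality. The same argument applies at $\cT_-$.
\end{proof}

\section{Uniqueness and index near a nondegenerate hypersurface}

In this section $n\ge2$, $h$ is arbitrary, and $\Omega$ is an embedded $c$-boundary with $\Sigma\ne\emptyset$. We treat two problems together.
\begin{itemize}
\item The \emph{free problem} is \eqref{eq:pde}. Here $\Omega$ is nondegenerate if $\ker J=0$.
\item In the \emph{constrained problem}, $h$ is replaced by $h+e_0\kappa/2$ for an unknown constant $\kappa$, and we require $\int_Mu=|M|-2|\Omega|$. Index and nullity are computed on functions of mean zero. Thus $\Omega$ is nondegenerate if $(f,\kappa)\mapsto(Jf+\kappa,\int_\Sigma f)$ is invertible.
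\end{itemize}
In the free problem we set $\kappa=0$. In the constrained one, convergence to $\Omega$ includes $\kappa\to0$.

\begin{theo}\label{theo:unique}
Suppose $\Omega$ is nondegenerate for one of these problems. For small $\eps$, that problem has a solution $u_\eps^\Omega$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item It converges to $\Omega$ with multiplicity one as $\eps\to0$.
\item If solutions $u_i$ converge to $\Omega$ with multiplicity one, then $u_i=u^\Omega_{\eps_i}$ for large $i$.
\item It is nondegenerate and has the same index as $\Omega$.
\end{enumerate}
\end{theo}

\begin{rema}\label{rema:unique}
Existence near minimal and constant mean curvature hypersurfaces is due to Pacard--Ritor\'e \cite{PR}, and we follow their reduction. For $h\equiv0$, uniqueness was proved in \cite{GMN}. That the asymptotics \ref{C} should yield uniqueness in general was suggested in \cite{M}.
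\end{rema}

Fix $\alpha=\frac1{10}$. Let $\|\cdot\|_{j,\eps}$ denote the $C^{j,\alpha}$ norm taken at scale $\eps$. Use Fermi coordinates $(y,z)$ about $\Sigma$. Let $\mbh_\eps$ be $\mbh(z/\eps)$, cut off so that it equals $\pm1$ for $|z|\ge\delta$, and put
\[
Z=\eps\partial_z\mbh_\eps,\qquad\Pi\psi(y)=\eps^{-1}\int\psi(y,z)Z\,dz,\qquad L=\eps^2\Delta-W''(\mbh_\eps).
\]
Then $\Pi Z=e_0+o(1)$ is a constant and $\Pi(\partial_zZ)=0$. Define
\[
\mathcal E=\Pi L-\eps^2\Delta_\Sigma\Pi,\qquad T\psi=L\psi-\frac{\mathcal E\psi+\Pi\psi}{\Pi Z}\,Z,
\]
so that $\Pi T\psi=(\eps^2\Delta_\Sigma-1)\Pi\psi$. In Appendix \ref{app:linear} we check that $T$ is invertible and
\begin{equation}\label{eq:linear}
\|\mathcal E\psi\|_{0,\eps}\le C\eps\|\psi\|_{2,\eps},\qquad\|\psi\|_{2,\eps}\le C\|T\psi\|_{0,\eps}.
\end{equation}

\begin{proof}[Proof of (a)]
Let $\Phi_f(y,z)=(y,z+\chi(z)f(y))$, where $\chi=1$ for $|z|\le2\delta$ and $\chi=0$ for $|z|\ge3\delta$. We seek $v$ in the form
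\begin{equation}\label{eq:ansatz}
v\circ\Phi_f=\mbh_\eps+\eps\psi,\qquad\Pi\psi=0 .
\end{equation}
Let the subscript $t$ in $|\cdot|_t$, $\Delta_t$, $H_t$ refer to the hypersurface $\{z=t\}$. After division by $\eps$, equation \eqref{eq:v} becomes
\begin{equation}\label{eq:reduced}
L\psi-(Jf+\kappa)Z+G=0,\qquad G=|\nabla f|_f^2\,\partial_zZ+R,
\end{equation}
where
\begin{align*}
R={}&\big(|\nabla f|^2_{z+f}-|\nabla f|^2_f\big)\partial_zZ+\big(H_{z+f}-\Delta_{z+f}f-c\circ\Phi_f+Jf\big)Z\\
&+\eps^2(\Delta_{\Phi_f^*g}-\Delta_g)\psi+\eps R'.
\end{align*}
Here $R'$ is a polynomial in $\psi$ whose coefficients are bounded and smooth in $(f,\kappa)$. It also absorbs the exponentially small cutoff errors.

Equation \eqref{eq:reduced} together with $\Pi\psi=0$ is equivalent to
\begin{equation}\label{eq:system}
Jf+\kappa=\frac{\mathcal E\psi+\Pi R}{\Pi Z},\qquad T\psi=-G+\frac{\Pi G}{\Pi Z}\,Z .
\end{equation}
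Consider the set
\[
\mathcal B=\{\|f\|_{C^{2,\alpha}}+|\kappa|\le\eps^{3/4},\ \|\psi\|_{2,\eps}\le\eps^{1/3}\}.
\]
For two of its points, write $X$ for the distance between their $(f,\kappa)$ components and $Y$ for the distance between their $\psi$ components. Since $zZ=O(\eps)$ and $z\partial_zZ=O(1)$, the formula for $R$ gives the following on $\mathcal B$, in the norm $\|\cdot\|_{0,\eps}$:
\begin{itemize}
\item $R=O(\eps)$, and its increments are $O(\eps^{1/3}X+\eps^{3/4}Y)$;
\item $G=O(\eps^{1/2})$, and its increments are $O(\eps^{-1/4}X+\eps^{3/4}Y)$.
\end{itemize}
The volume constraint, when present, reads $\int_\Sigma f=O(\eps)$, with increments $O(\eps^{3/4}X+\eps Y)$ on the right.

Passing from $\|\cdot\|_{0,\eps}$ to $C^{0,\alpha}$ costs a factor $\eps^{-\alpha}$. Invert the left sides of \eqref{eq:system}, using nondegeneracy and \eqref{eq:linear}. The resulting map sends $\mathcal B$ to itself and is a contraction for the distance $X+\eps^{1/2}Y$. Its unique fixed point defines $u_\eps^\Omega$, and (a) follows from \eqref{eq:ansatz}.
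\end{proof}

\begin{proof}[Proof of (b)]
It suffices to write $v_i$ in the form \eqref{eq:ansatz} with $(f,\kappa,\psi)\in\mathcal B$.

By \ref{C}, $\{u_i=0\}$ is the graph of a function $f^0$ that tends to $0$ in $C^{2,\alpha}$, and $\|\cM(f^0)-\kappa\|_{C^{0,\alpha}}\le C\eps^{1-\alpha}$. In the constrained problem we also have $\int_\Sigma f^0=O(\eps+\|f^0\|_{C^0}^2)$. Nondegeneracy gives
\[
\|f^0\|_{C^{2,\alpha}}+|\kappa|\le C\eps^{1-\alpha}.
\]
The signed distance to the graph is $(z-f^0)(1+O(\|\nabla f^0\|_{C^0}^2))$. So \eqref{eq:expansion}, \eqref{eq:decay} and Schauder estimates give $\|v\circ\Phi_{f^0}-\mbh_\eps\|_{2,\eps}\le C\eps$.

Put $f=f^0+\eps k$. At each $y$, the condition $\Pi(v\circ\Phi_f-\mbh_\eps)=0$ is a scalar equation for $k(y)$, with derivative $e_0+o(1)$ near $k=0$. The implicit function theorem solves it with $\|k\|_{2,\eps}\le C\eps$. So \eqref{eq:ansatz} holds, with
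\[
\|f\|_{0,\eps}+\|\nabla f\|_{0,\eps}\le C\eps^{1-\alpha},\qquad\|\nabla^2f\|_{0,\eps}+\|\psi\|_{2,\eps}\le C .
\]
These bounds and the formula for $R$ give $\|R\|_{0,\eps}\le C\eps^{1-\alpha}$. The first equation of \eqref{eq:system} then yields $\|f\|_{C^{2,\alpha}}\le C\eps^{1-2\alpha}=C\eps^{4/5}$. The second yields $\|\psi\|_{2,\eps}\le C\eps^{1/2}$. Hence $(f,\kappa,\psi)\in\mathcal B$ for large $i$.
\end{proof}

\begin{proof}[Proof of (c)]
We use \ref{D} and treat the constrained problem. For the free one, omit the mean value conditions.

Suppose $Q<0$ on a finite-dimensional space of functions $f$ of mean zero. Choose $t_i(f)=o(1)\|f\|_{L^2}$, linear in $f$, so that $(f-t_i(f))Z_i$ has mean zero on $M$. Then $Q_i$ is negative on these functions. So the index of $u_i$ is at least that of $\Omega$.

Conversely, suppose $\int_Mw=0$ and $Q_i(w)\le0$. By \ref{D},
\[
\|w^\parallel\|_{H^1}\le C\|w^\parallel\|_{L^2},\qquad\|w^\perp\|_{L^2}\le C\eps_i^{3/2}\|w^\parallel\|_{L^2}.
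\]
It follows that $\int_\Sigma w^\parallel=o(1)\|w^\parallel\|_{L^2}$ and $Q(w^\parallel)\le o(1)\|w^\parallel\|_{L^2}^2$. It also follows that $w\mapsto w^\parallel$ is injective on any linear space of such $w$. By the min-max principle, the index plus the nullity of $u_i$ is at most the index plus the nullity of $\Omega$, for large $i$. The nullity of $\Omega$ is zero, so (c) follows.
\end{proof}

If $\Omega=\emptyset$ or $\Omega=M$, the free version of Theorem \ref{theo:unique} is immediate. In that case convergence to $\pm1$ is uniform, and the energy is strictly convex among functions uniformly close to $\pm1$.

\section{Proof of Theorem \ref{theo:main}}

\begin{proof}[Proof of (a)]
Combine Proposition \ref{prop:limit} and Theorem \ref{theo:touch}.
\end{proof}

\begin{proof}[Proof of (b)]
Let $u_i$ be solutions with $\eps_i\to0$, $\limsup E_{\eps_i,h}[u_i]\le\Lambda$, and index at most $p$. By (a) and bumpiness, a subsequence converges with multiplicity one to an embedded nondegenerate $\Omega$. The energies converge to $A_c[\Omega]$. By Theorem \ref{theo:unique},
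\begin{equation}\label{eq:identify}
u_i=u_{\eps_i}^\Omega\text{ for large }i,\quad\text{and}\quad\Omega\in\cC .
\end{equation}

Suppose $\cC$ contains infinitely many distinct sets $\Omega_j$. Their perimeters are bounded, so we may assume that $\Omega_j\to\Omega$ in $L^1$ and $\Omega_j\ne\Omega$. Apply \eqref{eq:identify} to $u^{\Omega_j}_{\eps_j}$, with $\eps_j\to0$ sufficiently fast. This shows that $\Omega\in\cC$. Now decrease $\eps_j$ so that also $u_{\eps_j}^{\Omega_j}\ne u_{\eps_j}^\Omega$, which is possible because the two families have different limits. This contradicts \eqref{eq:identify}. So $\cC$ is finite.

For small $\eps$ the solutions $u^\Omega_\eps$, $\Omega\in\cC$, are distinct and have energy below $\Lambda$. Theorem \ref{theo:unique} gives their index and nondegeneracy. By \eqref{eq:identify} there are no other solutions with these bounds.
\end{proof}

\begin{proof}[Proof of (c)]
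A constrained critical point $u_i$ solves \eqref{eq:pde} with a constant $h_i$. Its free index exceeds its constrained index by at most one. The energy bound gives $u_i\to1-2\cdot\mathbf 1_\Omega$ in $L^1$ along a subsequence, with $|\Omega|=\mathfrak v$.

Choose a vector field $\mathbf X$ with $\int_\Omega\divg\mathbf X\ne0$. Multiplying \eqref{eq:pde} by $\nabla u_i\cdot\mathbf X$ and integrating gives $|h_i\int_Mu_i\divg\mathbf X|\le C$. So $h_i$ is bounded, and we may assume it converges.

If $h_i\to0$, Proposition \ref{prop:limit} and the maximum principle show that $\partial\Omega$ is a smooth embedded minimal hypersurface. This is excluded by hypothesis. Otherwise the limit constant is admissible, and $u_i$ converges with multiplicity one to a $c$-boundary of volume $\mathfrak v$. By hypothesis it is embedded and nondegenerate. The constrained case of Theorem \ref{theo:unique} gives \eqref{eq:identify}, and we conclude as in (b).
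\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:morse}]
We may assume $p\ge1$. Modify $W$ outside $[-2,2]$ so that $W''$ is bounded and at least $1$ there. For small $\eps$ the critical points are unchanged, and $E_{\eps,h}$ is $C^2$ on $H^1(M)$ and satisfies the Palais--Smale condition.

There is a path $\phi_t$ from $1$ to $-1$ with $|\phi_t|\le1$ and with energy bounded independently of $\eps$ \cite{G}. Deform $u$ linearly to its truncation to $[-1,1]$, and then along $\min\{u,\phi_t\}$. This contracts each sublevel set $\{E_{\eps,h}\le\Lambda\}$ inside $\{E_{\eps,h}\le\Lambda+C\}$, with $C$ independent of $\eps$ and $\Lambda$.

Choose $\Lambda$ so that every embedded $c$-boundary of index at most $p$ has $A_c<\Lambda-1$. Apply Theorem \ref{theo:main} (b) at the level $\Lambda+C+2$. Below that level there are exactly $N_j$ critical points of each index $j\le p$. They are nondegenerate and have energy below $\Lambda$. A small Marino--Prodi perturbation makes the other critical points nondegenerate and keeps their indices above $p$ \cite{LS}.

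Let $X\subset X'$ be regular sublevel sets of the perturbed functional, at levels near $\Lambda$ and $\Lambda+C+1$. Then $X$ is contractible in $X'$, and $X'$ is obtained from $X$ by attaching cells of dimension greater than $p$. So the reduced homology of $X$ vanishes in degrees below $p$. The $p$-th strong Morse inequality for $X$ gives the claim.
\end{proof}

\section{Open questions}\label{sec:open}

\begin{enumerate}
\item \textbf{Higher dimensions.} For $n\ge8$ limit interfaces may be singular, and we have no substitute for bumpiness. Is the number of solutions of bounded energy and index eventually constant in a generic metric?
\item \textbf{Surfaces.} For $n=2$, points of $\cP$ may be junctions. Our results say nothing about these, nor about Arnold's conjecture on closed curves of prescribed geodesic curvature.
\item \textbf{Self-tangencies at fixed volume.} Can embeddedness be dropped from the hypotheses of Theorem \ref{theo:main} (c)? The proof of Theorem \ref{theo:touch} would need an $o(m_i)$ bound for the volume displaced near $\cP$.
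\end{enumerate}

\appendix

\section{$C^1$ compactness of the sheets}\label{app:C1}

\begin{lemm}\label{lemm:C1}
There is $\theta=\theta(n)>0$ with the following property. Let $f_i:B_1^{n-1}\to\RR$ be smooth, with $f_i(0)=0$ and $|\nabla f_i|\le\theta$. Suppose that the ambient metrics converge smoothly and are $\theta$-close to Euclidean in $C^1$, and that $c_i\to c$ smoothly. Suppose that the graphs satisfy \eqref{eq:force} on all balls, with $\eps_i\to0$ and $\delta_i:=\eps_i\sup|H-c_i|\to0$. Then a subsequence converges in $C^1_{\mathrm{loc}}$ to a smooth graph with $H=c$.
\end{lemm}

\begin{proof}
We have $|\Delta f_i|\le C\theta|\nabla^2f_i|+C(|H|+1)$. For balls about a fixed interior point, put
\[
\Phi(r)=r\Big(\fint_{B_r}|\nabla^2f_i|^{3/2}\Big)^{2/3},\qquad\Psi(r)=r\Big(\fint_{B_r}(|H|+1)^{3/2}\Big)^{2/3}.
\]
Interpolating between \eqref{eq:force} and the supremum bound gives
\[
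\Psi(r)\le Cr+C\min\{(\delta_i\eps_i/r)^{1/3},\ \delta_ir/\eps_i\}.
\]
Split $f_i$ on $B_r$ into a harmonic function and a Newtonian potential. The Calder\'on--Zygmund inequality gives $\Phi(\tau r)\le(C\tau+C_\tau\theta)\Phi(r)+C_\tau\Psi(r)$ for $\tau\le\frac14$. Choose $\tau$ and then $\theta$ so that the first coefficient is at most $\frac12$.

At a fixed interior scale $r_0$, \eqref{eq:force} bounds $\Phi(r_0)$. Iterating and summing, we get
\[
\sum_{j\ge\ell}\Phi(\tau^jr_0)\le C2^{-\ell}+C\delta_i^{1/3}.
\]
By the Poincar\'e inequality, the right side also bounds the oscillation of $\nabla f_i$ at scale $\tau^{\ell+1}r_0$, up to a constant. Since $\delta_i\to0$, the gradients are locally equicontinuous. Any $C^1$ limit solves $H=c$ weakly, by \eqref{eq:force}, and is therefore smooth.
\end{proof}

\section{Derivation of \eqref{eq:linear}}\label{app:linear}

Near $\Sigma$ we have $\Delta=\partial_z^2+\Delta_\Sigma+(\Delta_z-\Delta_\Sigma)+H_z\partial_z$. The operator $\Pi$ commutes with $\Delta_\Sigma$. Integration by parts shows that $\Pi(\eps^2\partial_z^2\psi-W''(\mbh_\eps)\psi)$ is exponentially small. The coefficients of $\Delta_z-\Delta_\Sigma$ are $O(|z|)$, and $zZ=O(\eps)$. This proves the bound for $\mathcal E$.

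Schauder estimates now give $\|\psi\|_{2,\eps}\le C(\|T\psi\|_{0,\eps}+\sup|\psi|)$. If the second estimate in \eqref{eq:linear} fails, there are $\eps_i\to0$ and $\psi_i$ with $\sup|\psi_i|=1$ and $\|T\psi_i\|_{0,\eps_i}\to0$. Since $\Pi T=(\eps^2\Delta_\Sigma-1)\Pi$, the maximum principle gives $\Pi\psi_i\to0$ uniformly.

Blow up at a maximum point of $|\psi_i|$. The limit is a nonzero bounded function $\psi$ on $\RR^n$ of one of two kinds. Either $\Delta\psi=2\psi$, which is impossible. Or $\Delta\psi=W''(\mbh(x_n))\psi$ and $\int\psi\,\mbh'\,dx_n=0$. This is also impossible, because every bounded solution of the latter equation is a constant multiple of $\mbh'$ \cite[Section 7]{PR}.

Finally, $T$ differs from $\eps^2\Delta-2$ by the sum of a small operator and a compact one. So it is Fredholm of index zero, and the estimate makes it invertible.

\end{document}
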